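\documentclass{article}

\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\hh}{{\mathbb{H}}}
\newcommand{\cc}{{\mathbb{C}}}
\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\zz}{{\mathbb{Z}}}
\newcommand{\pp}{{\mathbb{P}}}
\newcommand{\ff}{{\mathbb{F}}}
\newcommand{\trig}{{\mathcal{T}}}
\newcommand{\lin}{{\mathcal{L}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}

\title{\bf Sums of squares on compact real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves that every real affine algebra of dimension at most two whose set of real points is compact has finite Pythagoras number. For the sphere and the torus this number is four. In particular, a nonnegative ternary form becomes a sum of four squares after multiplication by a power of $x_1^2+x_2^2+x_3^2$, and a nonnegative trigonometric polynomial in two variables is a sum of two hermitian squares. A matrix version of the last result solves the unitary completion problem in two variables. The proofs remove, one at a time, the poles of a quotient of quaternionic or matrix polynomials.
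\end{abstract}


\section{Introduction}

Let $1,i,j,k$ be the usual basis of the quaternions $\hh$ and let $R$ be a commutative $\rr$-algebra. To an element $a=a_0+a_1i+a_2j+a_3k$ of $R\otimes\hh$ we attach its \textit{conjugate} and its \textit{symmetrization}
$$a^c=a_0-a_1i-a_2j-a_3k,\qquad a^s=aa^c=a_0^2+a_1^2+a_2^2+a_3^2.$$
For functions of one quaternionic variable, C. Stoppato \cite{poles} based a theory of poles on the formula $a^{-1}=(a^s)^{-1}a^c$. It places the poles of a noncommutative quotient on the zero-set of a central function, from which they can be factored out one at a time. We carry this idea over to two real variables, where it bears on the following invariant.

\begin{defi}
The \textnormal{Pythagoras number} $p(R)$ is the least $n\leq\infty$ such that every sum of squares in $R$ is a sum of $n$ squares.
\end{defi}

Call \textit{affine} a finitely generated $\rr$-algebra, and \textit{real} a domain whose field of fractions can be ordered. Choi, Dai, Lam and Reznick \cite{cdlr} proved that the Pythagoras number is finite for affine algebras of dimension one. They proved that it is infinite for $\rr[x,y]$ and for all real affine domains of dimension at least three. The general case of dimension two was left open: can a real surface have finite Pythagoras number? Further surfaces with infinite Pythagoras number have since been found, see \cite{bk}. Scheiderer \cite{scheiderer} proved that on a nonsingular affine surface with compact real locus every nonnegative polynomial is a sum of squares, but gave no bound on their number. To our knowledge, finiteness was not known for any real surface.

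We begin with the sphere $S^2$. By a theorem of Hilbert, a nonnegative polynomial on $S^2$ is the symmetrization of a rational quaternionic function. In sections \ref{divisorsection} and \ref{removalsection} we show that the zeros and poles of such functions can be prescribed at will. In section \ref{foursection} we deduce the following.

\begin{thm}\label{introsphere}
A real polynomial which is nonnegative on $S^2$ coincides on $S^2$ with a sum of four squares of polynomials. If $f$ is a nonnegative form in three variables, then $(x_1^2+x_2^2+x_3^2)^Nf$ is a sum of four squares of forms for all large $N$.
\end{thm}

The second statement unites two results: that of Hilbert \cite{hilbert}, with four squares and an unspecified denominator, and that of Reznick \cite{reznick} and Scheiderer \cite{scheiderer}, with this denominator and an unspecified number of squares.

In section \ref{torussection} we turn to matrices on the torus $T^2=\{|z_1|=|z_2|=1\}$. Let $\trig=\cc[z_1^{\pm1},z_2^{\pm1}]$, and let $C^*$ be the matrix over $\trig$ which is the conjugate transpose of $C$ on $T^2$.

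\begin{thm}\label{introtorus}
Let $H$ be an $n\times n$ matrix over $\trig$ which is positive semidefinite on $T^2$. Let $r\geq 1$ be its generic rank and let $\Delta\neq0$ be a principal minor of order $r$.
\begin{enumerate}
\item $H=C^*C$ for an $r\times n$ matrix $C$ over $\trig$ if, and only if, $\Delta=g^*g$ for some $g\in\trig$.
\item In all cases, $H=C^*C$ for an $(r+1)\times n$ matrix $C$ over $\trig$.
\end{enumerate}
In particular, every nonnegative trigonometric polynomial in two variables has the form $|g_1|^2+|g_2|^2$ with $g_1,g_2\in\trig$.
\end{thm}

The existence of some factorization $H=C^*C$ is due to Dritschel \cite{dritschel}, whose bound on the number of rows grows with the degree of $H$. For real symmetric matrices in one variable, the analogue of theorem \ref{introtorus} can be found in \cite{hs}. The theorem also shows that orthonormal rows over $\trig$ can always be completed to a unitary matrix over $\trig$. This problem comes from the construction of wavelets; it is solved in one variable in \cite{lls} and posed in several variables in \cite{park}.

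Our main result, proven in section \ref{surfacesection}, covers all compact surfaces, singular or not.

\begin{thm}\label{intromain}
Let $R$ be an affine $\rr$-algebra of Krull dimension at most two. If the set of real points of $R$ is compact, then $p(R)<\infty$.
\end{thm}

By the results of \cite{cdlr} recalled above, neither hypothesis can be omitted. Besides the idea taken from \cite{poles}, we use two classical ones from the arithmetic of quadratic forms: we change a lattice at one prime at a time, as in Kneser's method of neighbors \cite{kneser}, and we lift elementary matrices from a residue ring, as in the proofs of strong approximation.


\section{Preliminary results}\label{preliminarysection}

We first list the theorems that we use without proof.

\begin{thm}[\cite{hilbert, cep}]\label{hilbert}
Every nonnegative element of $\rr(s_1,s_2)$ is a sum of four squares in $\rr(s_1,s_2)$. Some are not sums of three squares.
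\end{thm}

By stereographic projection, the fields of real rational functions on $S^2$ and on $T^2$ are both isomorphic to $\rr(s_1,s_2)$.

\begin{thm}[\cite{witt}]\label{witt}
If a function field in one variable over $\rr$ cannot be ordered, then each of its elements is a sum of two squares.
\end{thm}

\begin{thm}[\cite{schmudgen}]\label{schmudgen}
If the set of real points of an affine $\rr$-algebra $R$ is compact, then each element of $R$ which is strictly positive on that set is a sum of squares in $R$.
\end{thm}

\begin{thm}[Birkhoff factorization, see \cite{hm}]\label{birkhoff}
Let $\ff$ be a field. Every $G\in GL_r(\ff[z^{\pm1}])$ can be written as $G_-\diag(z^{m_1},\dots,z^{m_r})G_+$ with $G_-\in GL_r(\ff[z^{-1}])$, $G_+\in GL_r(\ff[z])$ and $m_l\in\zz$.
\end{thm}

We also use the Fej\'er--Riesz theorem: a rational function which is nonnegative on the unit circle equals $|g|^2$ there, for a rational function $g$.

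Throughout the paper, a \textit{prime} of a normal noetherian domain $R$ is a prime ideal $P$ of height one. The ring $R_P$ is a discrete valuation ring, with valuation $\ord_P$ and residue field $\kappa(P)$, and $R=\bigcap_PR_P$. Over a Dedekind domain, a family of local lattices which are almost all spanned by one fixed basis is the family of localizations of its intersection.

Finally, a subgroup of $SL_2(\cc)$ generated by one-parameter subgroups is the connected Lie subgroup whose real Lie algebra is generated by their tangent vectors. We write $E_{12},E_{21}$ for the off-diagonal matrix units.

\begin{lem}\label{lie}
A subgroup of $GL_2(\cc)$ which contains $SU(2)$ and a matrix $\diag(a,b)$ with $|a|\neq|b|$ contains $SL_2(\cc)$.
\end{lem}

\begin{proof}
For all $\eta\in\cc$, the Lie algebra of $SU(2)$ contains $\eta E_{12}-\bar\eta E_{21}$, and its conjugate by $\diag(a,b)$ contains $\eta E_{12}-|b/a|^{2}\bar\eta E_{21}$. These elements span $\cc E_{12}+\cc E_{21}$ over $\rr$, and this space generates $\mathfrak{sl}_2(\cc)$.
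\end{proof}


\section{Divisors of quaternionic functions}\label{divisorsection}

In this section and in the next two, we let
$$B=\rr[t,u,v]/(t^2+u^2+v^2-1),\qquad A=B\otimes\hh,\qquad D=K\otimes\hh,$$
where $K$ is the field of fractions of the regular domain $B$. Since $K$ can be ordered, $D$ is a skew field. We identify $\cc$ with $\rr+\rr i\subset\hh$ and set
$$w=u+iv,\qquad \phi=ww^c=1-t^2.$$
Each $a\in A$ can be written as $p+qj$ with $p,q\in B\otimes\cc$. We have $jq=q^cj$ and $a^s=pp^c+qq^c$.

For a prime $P$ of $B$, let $A_P=B_P\otimes\hh$. We say that $a\in D$ is a \textit{unit at} $P$ if it is a unit of $A_P$. By the formula $a^{-1}=(a^s)^{-1}a^c$, an element of $A_P$ is a unit at $P$ exactly when $\ord_P(a^s)=0$. The residue algebra $\kappa(P)\otimes\hh$ is either a skew field or isomorphic to $M_2(\kappa(P))$. In the latter case we call $P$ \textit{split}, and we denote by $\lin(P)$ the set of nonzero proper right ideals of the residue algebra. Such an ideal consists of the matrices whose image lies in a given line, so that $\lin(P)$ is a projective line. The units at $P$ act on it by left multiplication.

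\begin{lem}\label{local}
Let $\pi$ be a uniformizer of $B_P$.
\begin{enumerate}
\item If $P$ is not split, then every $a\in D^\times$ is a power of $\pi$ times a unit at $P$.
\item If $P$ is split, then the maximal right ideals of $A_P$ are the inverse images of the elements of $\lin(P)$. There exists $h\in A_P$ with $\ord_P(h^s)=1$, and $hA_P$ is a maximal right ideal for every such $h$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case, write $a=\pi^la'$ with $a'\in A_P\setminus\pi A_P$. The residue of $a'$ is invertible, so $\ord_P(a'^s)=0$.

In the second case, the first assertion holds because $\pi A_P$ lies in the Jacobson radical of $A_P$. Lift a matrix of rank one to $h\in A_P$, and pick $e\in\{1,i,j,k\}$ such that the $e$-coordinate $h_e$ of $h$ is a unit. Since $(h+\pi e)^s=h^s+2\pi h_e+\pi^2$, either $h$ or $h+\pi e$ has symmetrization of order $1$. If $\ord_P(h^s)=1$, then $hA_P$ contains $hh^cA_P=\pi A_P$ and the residue of $h$ has rank one. Thus $hA_P$ is maximal.
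\end{proof}

The next definition records the zeros and poles of a function together with their directions.

\begin{defi}
A \textnormal{divisor} is a family $(a_PA_P)_P$, where $a_P\in D^\times$ is a unit at $P$ for almost all $P$. It is \textnormal{principal} if there exists $q\in D^\times$ with $qA_P=a_PA_P$ for all $P$.
\end{defi}

We slice the sphere by the planes on which $t$ is constant. A prime $P$ is called \textit{horizontal} if $P\cap\rr[t]=0$, and \textit{vertical} otherwise. The vertical primes are the ideals $\pi B$ with $\pi\in\rr[t]$ irreducible. Indeed, $u^2+v^2-\eta$ is irreducible over $\rr$ for all $\eta\in\rr$, and over $\cc$ for all $\eta\neq0$. The horizontal primes correspond to the maximal ideals of the Dedekind domain $B_F=F[u,v]/(u^2+v^2-\phi)$, where $F=\rr(t)$.

\begin{prop}\label{horizontal}
Every right ideal of $A_F=B_F\otimes\hh$ is principal. Consequently, for every divisor $(a_PA_P)_P$ there exists $q\in D^\times$ with $qA_P=a_PA_P$ for all horizontal $P$.
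\end{prop}

\begin{proof}
Let $S=B_F\otimes\cc$. Since $w^c=\phi w^{-1}$, we have $S=F(i)[w^{\pm1}]$. A right ideal $I\neq0$ contains a nonzero symmetrization, so it has finite codimension $\delta$ over $F$. Let $l=\lfloor\delta/4\rfloor$. The elements $p_1+p_2j$, with $p_1,p_2\in F(i)[w]$ of degree at most $l$, form an $F$-space of dimension $4l+4>\delta$. Hence $I$ contains a nonzero element $a$ of this form.

On the right $S$-module $A_F=S\oplus jS$, left multiplication by $a$ has determinant $a^s=p_1p_1^c+p_2p_2^c\neq0$. This determinant only involves the powers $w^{-l},\dots,w^l$. Therefore $aA_F$ has codimension at most $2l$ over $F(i)$, and at most $4l\leq\delta$ over $F$. It follows that $aA_F=I$.

Given a divisor, the intersection of the $a_PA_P$ over the horizontal $P$ is a $B_F$-lattice with localizations $a_PA_P$. It is a right $A_F$-module and a scalar multiple of it is contained in $A_F$, so it has the form $qA_F$.
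\end{proof}

The vertical primes will be treated one at a time.

\begin{defi}
A prime $P$ is \textnormal{removable} if for each $a\in D^\times$ there exists $q\in D^\times$ such that $qA_P=aA_P$ and $q$ is a unit at all other primes.
\end{defi}

\begin{rmk}\label{correction}
Let $P$ be removable and let $q,a\in D^\times$. Apply the definition to $q^{-1}a$, obtaining $q_1$. Then $qq_1A_P=aA_P$, while $qq_1A_Q=qA_Q$ for all $Q\neq P$. Thus the divisor of $q$ can be changed arbitrarily at $P$ without being changed elsewhere.
\end{rmk}

Let $G(P)$ be the group of those $g\in D^\times$ which are units at all primes, except possibly at removable primes different from $P$.

\begin{lem}\label{criterion}
Let $P=\pi B$ be a vertical prime. If $P$ is not split, then it is removable. If $P$ is split, then it is removable provided that $G(P)$ is transitive on $\lin(P)$ and that $h^s\in\rr^\times\pi$ for some $h\in A$.
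\end{lem}

\begin{proof}
The element $\pi$ is a unit at all other primes, so the first statement follows from lemma \ref{local}.

Let $P$ be split. Each maximal right ideal of $A_P$ equals $ghA_P$ for some $g\in G(P)$. By remark \ref{correction}, applied at finitely many primes, it also equals $qA_P$ for some $q$ which is a unit at all $Q\neq P$.

Now let $a\in D^\times$. After multiplying by a power of $\pi$, we may suppose $a\in A_P$, and we use induction on $\ord_P(a^s)$. If this order is $0$, the element $1$ will do. Otherwise $a$ lies in a maximal right ideal $qA_P$, with $q$ as above. Then $a=qa'$ with $a'\in A_P$ and $\ord_P(a'^s)<\ord_P(a^s)$. If $q'$ serves for $a'$, then $qq'$ serves for $a$.
\end{proof}


\section{Removal of the poles}\label{removalsection}

We show that every vertical prime is removable. If $-1<\lambda<1$, the residue field of $(t-\lambda)B$ is the function field of a circle and can be ordered. This prime is not split, hence it is removable. Three kinds of primes remain, and each will be handled with the help of the previous ones.

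Let $\alpha$ be a nonreal number or $\pm1$, let $\pi\in\rr[t]$ be its minimal polynomial and let $P=\pi B$. The substitution
$$t\mapsto\alpha,\qquad u+iv\mapsto\zeta,\qquad u-iv\mapsto\phi(\alpha)\zeta^{-1}$$
identifies $\kappa(P)$ with $\cc(\zeta)$. Combined with
\begin{equation}\label{matrix}
p+qj\mapsto\begin{pmatrix}p&q\\-q^c&p^c\end{pmatrix},
\end{equation}
it identifies the residue algebra with $M_2(\cc(\zeta))$ and $\lin(P)$ with $\pp^1(\cc(\zeta))$. The constant quaternions of modulus $1$ map onto $SU(2)$.

\begin{prop}\label{complex}
If $\alpha\notin\rr$, then $P$ is removable.
\end{prop}

\begin{proof}
The element $h=t-\alpha$ has $h^s=\pi$. Let $\Gamma\subseteq GL_2(\cc[\zeta^{\pm1}])$ be the image of $A^\times$. By lemma \ref{criterion}, it suffices to prove that $\Gamma$ is transitive on $\pp^1(\cc(\zeta))$.

The element $x=ti+wj$ satisfies $x^2=-1$. Thus $\cos\theta+i\sin\theta$ and $\cos\theta+x\sin\theta$ are one-parameter subgroups of $A^\times$. With $Z=\diag(\zeta,1)$, their images are $Z\exp(\theta X_1)Z^{-1}$ and $Z\exp(\theta X_2)Z^{-1}$, where
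$$X_1=\diag(i,-i),\qquad X_2=\alpha X_1+Y,\qquad Y=E_{12}-\phi(\alpha)E_{21}.$$
Let $\mathfrak g$ be the real Lie algebra generated by $X_1,X_2$. It contains $Y=-\frac14[X_1,[X_1,X_2]]$. Hence it contains $\alpha X_1$ and, as $\alpha\notin\rr$, all of $\cc X_1$. Taking brackets with $\cc X_1$, we find that it contains $\cc(E_{12}+\phi(\alpha)E_{21})$ and then $\cc Y$. Since $\phi(\alpha)\neq0$, we get $\mathfrak g=\mathfrak{sl}_2(\cc)$.

Therefore $\Gamma\supseteq Z\,SL_2(\cc)Z^{-1}$. This group contains $\diag(2,1/2)$, so $\Gamma\supseteq SL_2(\cc)$ by lemma \ref{lie}. Multiplying antidiagonal elements of these two subgroups gives $\diag(\zeta,\zeta^{-1})\in\Gamma$. Conjugating their elementary matrices by the powers of this element, we obtain $1+\eta\zeta^lE_{12}$ and $1+\eta\zeta^lE_{21}$ for all $\eta\in\cc$, $l\in\zz$. The ring $\cc[\zeta^{\pm1}]$ is euclidean, so $\Gamma$ contains $SL_2(\cc[\zeta^{\pm1}])$, which is transitive.
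\end{proof}

As a consequence, for every vertical $P$ the group $G(P)$ of a real slice contains each $g\in A$ such that $g^s$ is a polynomial in $t$ without real roots. For $r\in\rr[t]$, $\eta\in\cc$ and $l\geq1$, choose a real $M>|\eta|^2/2$ and set
\begin{equation}\label{gamma}
\gamma=1+iMr^2\phi^l+r\eta w^lj.
\end{equation}
Then $\gamma^s=1+|\eta|^2X+M^2X^2$ with $X=r^2\phi^l$, and this polynomial has no real roots.

\begin{prop}\label{tangent}
If $\alpha=\pm1$, then $P$ is removable.
\end{prop}

\begin{proof}
The element $h=1-\alpha t+wj$ has $h^s=2(1-\alpha t)$. Since $\phi$ and $w^c$ are mapped to $0$, the element (\ref{gamma}) with $r=1$ is mapped to $1+\eta\zeta^lE_{12}$. So $G(P)$ acts on $\nu\in\cc(\zeta)\cup\{\infty\}$ by all the rotations in $SU(2)$, and by the addition of any polynomial without constant term.

If $\nu$ is not constant, rotate it so that $\nu(\infty)=\infty$ and subtract the nonconstant terms of its polynomial part. This lowers the degree of the rational function $\nu$. Hence every orbit contains a constant. The constants form a single orbit of $SU(2)$, so lemma \ref{criterion} applies.
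\end{proof}

The last slices are conics without real points. Here elementary matrices alone do not suffice, and we conjugate the elements (\ref{gamma}) by a function which vanishes along the slice.

\begin{prop}\label{pointless}
If $\lambda\in\rr$, $|\lambda|>1$ and $\pi=t-\lambda$, then $P=\pi B$ is removable.
\end{prop}

\begin{proof}
Let $\rho=\sqrt{\lambda^2-1}$ and $\tau=\lambda-\rho$. The element $h=t-\tau+wj$ has $h^s=-2\tau\pi$. In particular $P$ is split, by lemma \ref{local}.

Let $\zeta$ be the residue of $w/\rho$. The residue algebra consists of the elements $p+qj$ with $p,q\in\cc(\zeta)$, where $\zeta^c=-1/\zeta$. Its nonzero proper right ideals are generated by zero divisors. Each of them contains exactly one element of the form $1+\nu j$, and $\nu\nu^c=-1$. We may thus identify $\lin(P)$ with $\{\nu\in\cc(\zeta):\nu\nu^c=-1\}$, on which $p+qj$ acts by
\begin{equation}\label{action}
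\nu\mapsto\frac{p\nu+q}{p^c-q^c\nu}.
\end{equation}
We also use the coordinate $\mu=\nu/\zeta$, which satisfies $\mu\mu^c=1$. The group $G(P)$ induces the following transformations.

\begin{enumerate}
\item[(a)] The rotations of $\nu$ by $SU(2)$. They come from the constant quaternions.

\item[(b)] The map $\nu\mapsto-\zeta^2\nu$. It comes from $w$, which lies in $G(P)$ by proposition \ref{tangent}, since $w^s=1-t^2$.

\item[(c)] The maps $\mu\mapsto(p\mu+q)/(\bar q\mu+\bar p)$, for $p,q\in\cc$ with $|p|>|q|$. They come from $g=p(1+iM\pi)+\rho^{-1}qwj$. Indeed, $g$ has residue $p+q\zeta j$, and
$$g^s=|p|^2-|q|^2-2\lambda\rho^{-2}|q|^2\pi+(M^2|p|^2-\rho^{-2}|q|^2)\pi^2$$
has no real roots if $M$ is large.

\item[(d)] The maps $\frac1{\mu-1}\mapsto\frac1{\mu-1}+\beta_0-\beta_0^c$, for $\beta_0\in\zeta\,\cc[\zeta]$.
\end{enumerate}

To obtain (d), take $\gamma$ as in (\ref{gamma}) with $r=\pi$ and $l\geq2$. Then
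$$h\gamma h^{-1}=1-\frac1{2\tau}\,h\,(iM\pi\phi^l+\eta w^lj)\,h^c$$
belongs to $A$ and has symmetrization $\gamma^s$, so it lies in $G(P)$. The residue of $h$ is $\rho(1+\zeta j)$. For all $q\in\cc(\zeta)$ we have
$$(1+\zeta j)\,qj\,(1-\zeta j)=\beta(1-\zeta j),\qquad\beta=q\zeta^c-\zeta q^c.$$
Hence the residue of $h\gamma h^{-1}$ is $1+\beta(1-\zeta j)$, where $\beta=\beta_0-\beta_0^c$ and $\beta_0$ is a multiple of $\zeta^{l-1}$, which is arbitrary since $\eta$ is. By (\ref{action}), this element sends $\mu$ to the function $\mu'$ with
$$\mu'-1=\frac{\mu-1}{1+\beta(\mu-1)}.$$
Composing such maps gives (d).

We now prove, by induction on the degree $e$ of $\nu$, that the orbit of $\nu$ contains $\zeta$. By (a), we may suppose $\nu(0)=0$. The relation $\nu\nu^c=-1$ then gives $\nu(\infty)=\infty$, so $\mu$ has degree $e-1$. If $\mu$ is constant, then $|\mu|=1$ and (c) moves it to $1$. Otherwise (c) allows us to suppose that $\mu(0)$ is $\infty$, $0$ or $1$, without changing the degree of $\mu$.
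\begin{itemize}
\item If $\mu(0)=\infty$, then $\mu(\infty)=0$ and $\nu=\zeta\mu$ has degree $e-2$.
\item If $\mu(0)=0$, then $\mu(\infty)=\infty$. The inverse of (b) sends $\nu$ to $-\mu/\zeta$, which has degree $e-2$.
\item If $\mu(0)=1$, then $\sigma=1/(\mu-1)$ satisfies $\sigma^c=-1-\sigma$ and has poles at $0$ and $\infty$. If $\beta_0\in\zeta\,\cc[\zeta]$ is its polar part at $\infty$, then its polar part at $0$ is $-\beta_0^c$. By (d) we can remove both. The new $\mu$ has degree at most $e-3$, so the new $\nu$ has degree at most $e-2$.
\end{itemize}
Thus $G(P)$ is transitive on $\lin(P)$ and lemma \ref{criterion} applies.
\end{proof}

\begin{thm}[Prescribed zeros and poles]\label{principal}
Every divisor on the sphere is principal.
\end{thm}

\begin{proof}
Proposition \ref{horizontal} gives a function $q$ whose divisor differs from the given one only at finitely many vertical primes. All vertical primes are removable, so we conclude by remark \ref{correction}.
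\end{proof}

The corresponding statement for the plane is false: the ring $\hh[x,y]$ has projective ideals which are not principal \cite{os}. That ring has only constant units, whereas proposition \ref{complex} depends on the units $\cos\theta+x\sin\theta$ of $A$.


\section{Sums of four squares}\label{foursection}

The two statements of theorem \ref{introsphere} now follow quickly.

\begin{thm}\label{foursquares}
If $f\in B$ is nonnegative on $S^2$, then $f=q^s$ for some $q\in A$. Moreover, $p(B)=4$.
\end{thm}

\begin{proof}
Let $f\neq0$. By theorem \ref{hilbert}, $f$ is the symmetrization of an element of $D$. By lemma \ref{local}, $\ord_P(f)$ is therefore even whenever $P$ is not split. The same lemma provides, for every $P$, an element $a_P\in A_P$ with $\ord_P(a_P^s)=\ord_P(f)$.

By theorem \ref{principal}, there exists $q$ with $qA_P=a_PA_P$ for all $P$. Then $q\in\bigcap_PA_P=A$, and $q^s/f$ is a unit of $B$. The units of $B$ are constant, because the graded ring $\rr[t,u,v]/(t^2+u^2+v^2)$ associated to the degree filtration is a domain. The constant $q^s/f$ is positive, so we may rescale $q$ to get $q^s=f$.

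If $p(B)\leq3$, clearing denominators would give $p(K)\leq3$, against theorem \ref{hilbert}.
\end{proof}

\begin{cor}
If $f$ is a nonnegative form in $x=(x_1,x_2,x_3)$, then $|x|^{2N}f$ is a sum of four squares of forms for all large $N$.
\end{cor}

\begin{proof}
Let $2d$ be the degree of $f$. Apply theorem \ref{foursquares} on the sphere $S'=\{y\in\rr^3:|y|^2=y_1\}$, obtaining $f=\sum_{l=1}^4g_l^2$ on $S'$. The even map $x\mapsto x_1x$ sends $S^2$ into $S'$. Hence
$$x_1^{2d}f(x)=\sum_{l=1}^4g_l(x_1x)^2\qquad\text{on }S^2.$$
If $x_1^2$ divides a sum of squares in $B$, then each term vanishes on the circle $x_1=0$ and is therefore divisible by $x_1$ in $B$. Using this $d$ times, we get $g_l(x_1x)=x_1^dh_l(x)$ and $f=\sum h_l^2$ on $S^2$, where $h_l(-x)=(-1)^dh_l(x)$.

For a suitable $m$, each $h_l$ is thus the restriction of a form $H_l$ of degree $d+2m$. By homogeneity, $|x|^{4m}f=\sum H_l^2$. Since the symmetrization is multiplicative, further factors $|x|^2$ preserve sums of four squares.
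\end{proof}

\begin{ex}
Let $f(t,u)$ be nonnegative on the unit disk. Write $f=\sum_{l=1}^4(g_l+vh_l)^2$ on $S^2$, with $g_l,h_l\in\rr[t,u]$, and average over the sign of $v$. This gives
$$f=\sum_{l=1}^4g_l^2+(1-t^2-u^2)\sum_{l=1}^4h_l^2.$$
\end{ex}


\section{Factorization on the torus}\label{torussection}

We prove theorem \ref{introtorus} along the same lines, with hermitian lattices in place of right ideals. The involution $*$ acts on $L=\cc(z_1,z_2)$ and permutes the primes of $\trig$. Its fixed field $L_0$ is the field of real rational functions on $T^2$. A prime of $\trig$ is now called vertical if it is generated by $z_1-\alpha$ with $\alpha\in\cc^\times$, and horizontal otherwise.

Let $H,r,\Delta$ be as in the theorem. On $V=L^n/\ker H$, consider the form $\langle\xi,\xi'\rangle=\xi^*H\xi'$. Since $H$ is semidefinite on $T^2$, for each $\xi\neq0$ in $V$ the function $\langle\xi,\xi\rangle\in L_0$ is nonnegative and not identically zero. The Gram determinant of any basis of $V$ has the form $g^*g\Delta$ with $g\in L^\times$. Let $M$ be the image of $\trig^n$ in $V$.

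The \textit{dual} of a $\trig_P$-lattice $\Lambda\subset V$ is the $\trig_{P^*}$-lattice
$$\Lambda^\vee=\{\xi\in V:\langle\xi,\Lambda\rangle\subseteq\trig_P\}.$$
We have $M_{P^*}\subseteq M_P^\vee$ for all $P$, with equality for almost all $P$.

\begin{lem}\label{selfdual}
Suppose $\Delta=g^*g$ with $g\in\trig$. There exist $\trig_P$-lattices $\Lambda_P\supseteq M_P$, equal to $M_P$ for almost all $P$, such that $\Lambda_{P^*}=\Lambda_P^\vee$ for all $P$.
\end{lem}

\begin{proof}
In each pair $P\neq P^*$, choose one member $P$ and set $\Lambda_P=M_P$, $\Lambda_{P^*}=M_P^\vee$.

If $P=P^*$, let $\Lambda_P$ be maximal among the lattices $\Lambda$ with $M_P\subseteq\Lambda\subseteq\Lambda^\vee$. Since $\trig_P$ is obtained from its fixed ring by adjoining $i$, it has a uniformizer $\pi=\pi^*$, and $\kappa(P)=\kappa_0(i)$, where $\kappa_0$ is the residue field of the fixed ring. As $2$ is invertible, $\Lambda_P$ has an orthogonal basis $e_1,\dots,e_r$. Let $d_l=\langle e_l,e_l\rangle$. By maximality, each $\ord_P(d_l)$ is $0$ or $1$. By the hypothesis on $\Delta$, the sum of these orders is even.

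Suppose $\ord_P(d_1)=\ord_P(d_2)=1$. By theorem \ref{hilbert}, $d_1$ is a sum of squares in $L_0$. Its order is odd, so $\kappa_0$ cannot be ordered. By theorem \ref{witt}, there exists $\eta\in\trig_P$ with $\eta^*\eta\equiv-d_1/d_2$ modulo $\pi$. The vector $\xi=\pi^{-1}(e_1+\eta e_2)$ then satisfies $\langle\xi,\xi\rangle\in\trig_P$ and $\langle\xi,\Lambda_P\rangle\subseteq\trig_P$, against maximality. Hence all the $d_l$ are units and $\Lambda_P=\Lambda_P^\vee$.
\end{proof}

Fix such a family $(\Lambda_P)_P$. As on the sphere, we deal with all the horizontal primes at once.

\begin{lem}\label{torushorizontal}
$V$ has an orthonormal basis which spans $\Lambda_P$ for every horizontal $P$.
\end{lem}

\begin{proof}
Let $\ff=\cc(z_1)$. The intersection $\Lambda$ of the horizontal $\Lambda_P$ is a free $\ff[z_2^{\pm1}]$-module with localizations $\Lambda_P$. By self-duality, its Gram matrix $G$ lies in $GL_r(\ff[z_2^{\pm1}])$. The unit $\det G$ is fixed by $*$, so it lies in $\ff$.

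Factor $G$ as in theorem \ref{birkhoff}. Then $\sum m_l=0$, so $m_l\leq0$ for some $l$. Let $\xi$ be the $l$th column of $G_+^{-1}$. Both $\xi^*$ and $G\xi$ have entries in $\ff[z_2^{-1}]$, and so does $\xi^*G\xi$. Being fixed by $*$, the latter belongs to $\ff$. It is nonzero and nonnegative on the circle, so by the Fej\'er--Riesz theorem we can divide $\xi$ by an element of $\ff$ and obtain a unit vector of $\Lambda$.

The orthogonal complement of this vector in $\Lambda$ is again free, with invertible Gram matrix. We conclude by induction on $r$.
\end{proof}

We use this basis to identify $V$ with $L^r$, endowed with the standard form. Then $\Lambda_P=\trig_P^r$ for all but finitely many primes, and the exceptions are vertical. Write $U_r(\trig)$ and $U_r(L)$ for the groups of matrices with $U^*U=1$.

\begin{lem}\label{torusvertical}
Let $P=(z_1-\alpha)$. If $|\alpha|=1$, then $\Lambda_P=\trig_P^r$. If $|\alpha|\neq1$, there exists $U\in U_r(L)$ such that $U\Lambda_P=\trig_P^r$ and $U\in GL_r(\trig_Q)$ for all $Q\neq P,P^*$.
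\end{lem}

\begin{proof}
Let $|\alpha|=1$, so that $P=P^*$. Restricting to the circle $z_1=\alpha$ of $T^2$ shows that $\ord_P(\xi^*\xi)=2\min_l\ord_P(\xi_l)$ for all $\xi\in L^r$. Hence $\Lambda_P\subseteq\trig_P^r$, and equality holds because both lattices are self-dual.

Let $|\alpha|\neq1$, and let $\Gamma\subseteq GL_r(\cc[z_2^{\pm1}])$ be the image of $U_r(\trig)$ under $z_1\mapsto\alpha$. It contains $U(r)$ and the diagonal matrices whose entries are monomials in $\alpha$ and $z_2$. By lemma \ref{lie}, it contains the group $SL_2(\cc)$ acting on any two coordinates. Conjugating by diagonal matrices, we obtain all elementary matrices with monomial entries. Hence $\Gamma\supseteq SL_r(\cc[z_2^{\pm1}])$, and $\Gamma$ is transitive on the hyperplanes of $\kappa(P)^r=\cc(z_2)^r$.

The function $b=(z_1-\alpha)/(1-\bar\alpha z_1)$ satisfies $b^*b=1$. It is a uniformizer at $P$ and a unit at all $Q\neq P,P^*$. After multiplying by a power of $b$, we may suppose $\Lambda_P\subseteq\trig_P^r$.

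If the inclusion is strict, then by Nakayama's lemma the image of $\Lambda_P$ in $\kappa(P)^r$ lies in a hyperplane. An element of $U_r(\trig)$ moves this hyperplane to $\{\xi_1=0\}$. We then multiply by the unitary matrix $\diag(b^{-1},1,\dots,1)$. The lattice stays inside $\trig_P^r$ and the length of the quotient drops by one. After finitely many steps it equals $\trig_P^r$.
\end{proof}

\begin{proof}[Proof of theorem \ref{introtorus}]
If $H=C^*C$ and $C$ has $r$ rows, then $\Delta=g^*g$, where $g$ is the corresponding maximal minor of $C$.

Conversely, let $\Delta=g^*g$. The matrix $U$ of lemma \ref{torusvertical} also satisfies $U\Lambda_{P^*}=\trig_{P^*}^r$, by duality, and it preserves $\trig_Q^r$ for all other $Q$. After finitely many such changes of orthonormal basis, we have $\Lambda_P=\trig_P^r$ for all $P$. Then $M\subseteq\bigcap_P\trig_P^r=\trig^r$. The images in $V$ of the standard basis vectors of $\trig^n$ are the columns of a matrix $C$ over $\trig$ with $C^*C=H$.

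For the second statement, the semidefinite matrix $\diag(H,\Delta)$ has rank $r+1$ and has the principal minor $\Delta^2=\Delta^*\Delta$. Factor it by the first statement and delete the last column of the factor.
\end{proof}

Separating real and imaginary parts and arguing as at the end of the proof of theorem \ref{foursquares}, we see that the ring of real trigonometric polynomials in two variables has Pythagoras number $4$. Another consequence is the following.

\begin{cor}[Unitary completion]\label{completion}
If $H=H^*=H^2$ is a matrix over $\trig$ of rank $r\geq1$, then $H=C^*C$ for a matrix $C$ over $\trig$ with $CC^*=1_r$. Consequently, every matrix $W$ over $\trig$ with $WW^*=1$ can be completed, by adding rows, to a square unitary matrix over $\trig$.
\end{cor}

\begin{proof}
The exterior power $\wedge^rH$ is hermitian, with rank $1$ and trace $1$. Since $\trig$ is factorial, it equals $\eta\,\xi\xi^*$, where $\xi$ is a column with coprime entries and $\eta\in\trig$. From $\eta\,\xi^*\xi=1$ we see that $\eta$ is a unit which is positive on $T^2$, that is, a positive constant. Hence the principal minors of order $r$ have the form $g^*g$, and $H=C^*C$ for a matrix $C$ with $r$ rows.

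As $C$ has rank $r$, the relation $H^2=H$ gives $CC^*=1_r$. If $W$ is not already square, apply this to $H=1-W^*W$ and add the rows of $C$ to $W$.
\end{proof}

\begin{rmk}
Through the standard reduction to polyphase matrices, corollary \ref{completion} shows that every compactly supported orthonormal scaling function on $\rr^2$ has compactly supported orthonormal wavelets, with complex values. It also shows that a translation invariant orthogonal projection of finite range on $\ell^2(\zz^2,\cc^n)$ has an orthonormal basis of finitely supported Wannier functions. The one-dimensional case of this is treated in \cite{shr}.
\end{rmk}


\section{Compact surfaces}\label{surfacesection}

It remains to pass from the torus to an arbitrary surface. We encode a sum of squares by its Gram matrix with respect to a finite set of module generators, a device already used in \cite{cdlr}.

\begin{proof}[Proof of theorem \ref{intromain}]
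By Noether normalization, there exist $x,y\in R$ such that $R$ is generated, as a module over $\rr[x,y]$, by finitely many elements $e_1,\dots,e_n$. The real locus is compact, so after rescaling we may suppose $|x|<1$ and $|y|<1$ on it. By theorem \ref{schmudgen}, there exists $m$ such that each of
$$\omega_1=1-x^2,\qquad\omega_2=1-y^2,\qquad\omega_3=\omega_1\omega_2$$
is a sum of $m$ squares in $R$. We prove that $p(R)\leq(2n+2)(3m+1)$.

Let $f$ be a sum of squares in $R$ and let $e$ be the column $(e_1,\dots,e_n)^T$. Expressing each term by means of the generators, we find a matrix $N$ over the polynomial ring $\rr[X,Y]$ such that
$$f=e^TG(x,y)e,\qquad G=N^TN.$$
The $n\times n$ matrix $G(\cos\theta_1,\cos\theta_2)$ is positive semidefinite on the torus. By theorem \ref{introtorus}, it equals $C^*C$ for a matrix $C$ with at most $n+1$ rows. Stacking the real and imaginary parts of $C$, we get
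$$G(\cos\theta_1,\cos\theta_2)=W^TW,$$
where $W$ is a matrix of real trigonometric polynomials with at most $2n+2$ rows. Write
$$W=W_0+W_1\sin\theta_1+W_2\sin\theta_2+W_3\sin\theta_1\sin\theta_2,$$
where the entries of the $W_l$ are polynomials in $X=\cos\theta_1$ and $Y=\cos\theta_2$. Averaging over the signs of $\theta_1,\theta_2$ gives the polynomial identity
\begin{align*}
G={}&W_0^TW_0+(1-X^2)W_1^TW_1+(1-Y^2)W_2^TW_2\\
&+(1-X^2)(1-Y^2)W_3^TW_3.
\end{align*}
We substitute $x,y$ for $X,Y$ and evaluate on $e$. The result is
$$f=\sigma_0+\omega_1\sigma_1+\omega_2\sigma_2+\omega_3\sigma_3,$$
where each $\sigma_l$ is a sum of $2n+2$ squares in $R$. The bound follows.
\end{proof}

Together with Scheiderer's theorem \cite{scheiderer}, recalled in the introduction, this gives:

\begin{cor}
For every nonsingular affine real surface with compact real locus there exists a number $N$ such that every nonnegative polynomial on the surface is a sum of $N$ squares of polynomials.
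\end{cor}

\begin{rmk}
The bound in theorem \ref{intromain} depends on the algebra, and we do not know whether one bound serves for all nonsingular compact surfaces. None of our results gives an estimate for the degrees of the squares.
\end{rmk}


\begin{thebibliography}{20}

\bibitem{bk} K. B\l achut, T. Kowalczyk, Sums of squares on hypersurfaces. \textit{Results Math.} {\bf 79} (2024).

\bibitem{cep} J. W. S. Cassels, W. J. Ellison, A. Pfister, On sums of squares and on elliptic curves over function fields. \textit{J. Number Theory} {\bf 3} (1971), 125--149.

\bibitem{cdlr} M. D. Choi, Z. D. Dai, T. Y. Lam, B. Reznick, The Pythagoras number of some affine algebras and local algebras. \textit{J. Reine Angew. Math.} {\bf 336} (1982), 45--82.

\bibitem{dritschel} M. A. Dritschel, Factoring non-negative operator valued trigonometric polynomials in two variables. \textit{Math. Ann.} {\bf 391} (2025), 519--537.

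\bibitem{hs} C. Hanselka, R. Sinn, Positive semidefinite univariate matrix polynomials. \textit{Math. Z.} {\bf 292} (2019), 83--101.

\bibitem{hm} M. Hazewinkel, C. F. Martin, A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line. \textit{J. Pure Appl. Algebra} {\bf 25} (1982), 207--211.

\bibitem{hilbert} D. Hilbert, \"Uber tern\"are definite Formen. \textit{Acta Math.} {\bf 17} (1893), 169--197.

\bibitem{kneser} M. Kneser, Klassenzahlen definiter quadratischer Formen. \textit{Arch. Math.} {\bf 8} (1957), 241--250.

\bibitem{lls} W. Lawton, S. L. Lee, Z. Shen, An algorithm for matrix extension and wavelet construction. \textit{Math. Comp.} {\bf 65} (1996), 723--737.

\bibitem{os} M. Ojanguren, R. Sridharan, Cancellation of Azumaya algebras. \textit{J. Algebra} {\bf 18} (1971), 501--505.

\bibitem{park} H. Park, \textit{A computational theory of Laurent polynomial rings and multidimensional FIR systems}. Ph.D. thesis, University of California, Berkeley, 1995.

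\bibitem{reznick} B. Reznick, Uniform denominators in Hilbert's seventeenth problem. \textit{Math. Z.} {\bf 220} (1995), 75--97.

\bibitem{shr} P. Sathe, F. Harper, R. Roy, Compactly supported Wannier functions and strictly local projectors. \textit{J. Phys. A} {\bf 54} (2021), 335302.

\bibitem{scheiderer} C. Scheiderer, Sums of squares on real algebraic surfaces. \textit{Manuscripta Math.} {\bf 119} (2006), 395--410.

\bibitem{schmudgen} K. Schm\"udgen, The $K$-moment problem for compact semi-algebraic sets. \textit{Math. Ann.} {\bf 289} (1991), 203--206.

\bibitem{poles} C. Stoppato, Poles of regular quaternionic functions. \textit{Complex Var. Elliptic Equ.} {\bf 54} (2009), 1001--1018.

\bibitem{witt} E. Witt, Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper. \textit{J. Reine Angew. Math.} {\bf 171} (1934), 4--11.

\end{thebibliography}
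\end{document}
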